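\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{notation}[thm]{Notation}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\proj}{\operatorname{Proj}}
\newcommand{\defsp}{\operatorname{Def}}
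\newcommand{\red}{\operatorname{red}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rdown}[1]{\lfloor{#1}\rfloor}
\newcommand{\tsum}{{\textstyle\sum}}

\begin{document}

\title[Deformations of klt surface singularities]{Deformations of klt surface singularities\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the irreducible components of the deformation space of a klt surface singularity, in every characteristic and over the Witt vectors. They correspond to P-modifications, and their normalizations are smooth. We also show that the order of the singularity cannot increase under deformation. This proves the remaining part of a conjecture of Liedtke, Martin and Matsumoto.
\end{abstract}

\maketitle

\tableofcontents

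The deformations of a complex quotient singularity $S=\CC^2/G$ are controlled by birational geometry. Every nearby singularity is again a quotient \cite{EV}, and the irreducible components of $\defsp(S)$ correspond to certain partial resolutions of $S$, its P-modifications \cite{KSB}.

In characteristic $p$, the natural class to study is that of klt singularities. If $p\geq 7$, these are the quotients $\Aff^2/G$ by finite, linearly reductive group schemes \cite{LMM}. If $p\leq 5$ there are others, and the dual graph no longer determines the singularity \cite{Art77}. The complex proofs use vanishing theorems, semistable reduction and index 1 covers, and they do not carry over.

Extending a conjecture of Riemenschneider, \cite[Conj.12.1]{LMM} predicts that, in equal or mixed characteristic, linearly reductive quotients deform to linearly reductive quotients, the length of $G$ does not increase, and cyclic quotients deform to cyclic quotients. The first assertion is proved in \cite{ST}, and the third in \cite{Pfe}.

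Here we prove the second assertion, and we describe the irreducible components of $\defsp(S)$. Both results hold for all klt surface singularities, with no restriction on $p$.

\section{Orders and irreducible components}

Let $k$ be an algebraically closed field of characteristic $p\geq 0$, and $(s,S)$ a klt surface singularity over $k$. Its dual graph is also the dual graph of a unique complex singularity $\CC^2/G$, where $G$ acts freely outside the origin. We call
$$
\ord(s,S):=|G|
$$
the {\it order} of the singularity. For a linearly reductive quotient, this is the length of the group scheme; see (\ref{lrq.cor}).

A {\it 1-parameter deformation} is a deformation over a complete DVR with residue field $k$, of equal or mixed characteristic; see Notation~\ref{basic.not}.

\begin{thm}\label{order.thm}
Let $X\to\DD$ be a 1-parameter deformation of a klt surface singularity $(s,S)$, and $x$ a closed point of the geometric generic fiber $X_{\bar\eta}$ that specializes to $s$. Then $(x,X_{\bar\eta})$ is klt, and
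$$
\ord(x,X_{\bar\eta})\leq \ord(s,S).
$$
If equality holds, then $K_X$ is $\QQ$-Cartier at $s$.
\end{thm}

\begin{cor}\label{lmm.cor}
If an isolated, linearly reductive quotient singularity with group scheme $G_0$ deforms to one with group scheme $G_\eta$, then $|G_\eta|\leq |G_0|$. Together with \cite{ST,Pfe}, this proves all of \cite[Conj.12.1]{LMM}.
\end{cor}

Let $W$ be the ring of Witt vectors of $k$ if $p>0$, and $W:=k$ if $p=0$. We use $\defsp(S)$ for the spectrum of the miniversal deformation ring over $W$. Thus $\defsp(S)_k:=\defsp(S)\times_W k$ is the deformation space in equal characteristic. P-modifications are recalled in Definition~\ref{QP.defn}.

\begin{thm}\label{comp.thm}
Let $(s,S)$ be a klt surface singularity over $k$. For every P-modification $S_P\to S$ there is a power series ring $R_P$ over $W$ and a natural morphism $\spec R_P\to\defsp(S)$, such that
$$
\textstyle\coprod_P\spec R_P\to \red\defsp(S)
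\qtq{and}
\coprod_P\spec (R_P/pR_P)\to \red\bigl(\defsp(S)_k\bigr)
$$
are the normalizations. Both $\defsp(S)$ and $\defsp(S)_k$ are generically reduced.

In particular, there are bijections between
\begin{enumerate}
\item the irreducible components of $\defsp(S)$,
\item the irreducible components of $\defsp(S)_k$,
\item the P-modifications of $S$, and
\item the irreducible components of $\defsp(\CC^2/G)$, where $\CC^2/G$ has the same dual graph as $S$.
\end{enumerate}
\end{thm}

The local ingredient of Theorem~\ref{comp.thm} is the following classification.

\begin{thm}\label{T.thm}
Let $X\to\DD=\spec V$ be a 1-parameter deformation of a klt surface singularity $(s,S)$. Assume that the generic fiber is smooth and $K_X$ is $\QQ$-Cartier. Then $\omega_X^{[m]}|_S\cong\omega_S^{[m]}$ for every $m\in\ZZ$. Furthermore, either $S$ is smooth or Du~Val, or $X$ is formally isomorphic over $V$ to
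$$
\bigl(xy=z^{rn}+\tsum_{i=0}^{r-1}c_iz^{in}\bigr)/\tfrac1n(1,-1,a),
$$
where $n>1$, $(a,n)=1$, and the $c_i$ are in the maximal ideal of $V$.
\end{thm}

\begin{rems}{\ }
\begin{enumerate}
\item Corollary~\ref{lmm.cor} was proved in \cite{LMM} in dimensions $\geq 3$, for Gorenstein singularities, and in some further cases. For cyclic quotients it is in \cite{Pfe}. If $p=0$, Theorem~\ref{order.thm} can also be assembled from \cite[3.5]{KSB} and \cite{BL,LiuXu}.
\item For $p=0$, Theorem~\ref{comp.thm} is \cite[3.9]{KSB}, in the form given in \cite[Sec.5]{Kol23}. By (\ref{comp.thm}.4), the enumeration of the components for cyclic quotients in \cite{Ste} is valid in every characteristic.
\item For $p=0$, Theorem~\ref{T.thm} is due to \cite{LW,KSB}. For semistable minimal models with $p\geq 5$, see \cite{Kaw94,Kaw99}. Smoothings of these toric singularities are constructed for every $p$ in \cite{LN}.
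\item The list of nearby singularities does depend on $p$. If $p=2$, then the family $z^2=xy(x+y+t)$ deforms a $D_4$ point to four $A_1$ points. This is impossible over $\CC$.
\end{enumerate}
\end{rems}

{\it Sketch of the proofs.}
Given a 1-parameter deformation $X\to\DD$, we construct in (\ref{sim.thm}) a small modification $Y\to X$ such that $K_Y$ is $\QQ$-Cartier and nef over $X$. Only those flips are needed that \cite{HW,TY} provide in all characteristics. In place of a vanishing theorem, we use the smallness of $Y\to X$ to see that $Y_0$ is normal (\ref{normal.lem}). Then $Y_0\to S$ is a Q-modification in the sense of \cite{Kol23}.

The number $4/\ord$ is the normalized volume of \cite{Li}. It can only grow as we pass from $S$ to $Y_0$, and again from $Y_0$ to the generic fiber. This gives Theorem~\ref{order.thm}.

For Theorem~\ref{T.thm}, Riemann--Roch shows that the failure of base change for $\omega_X^{[m]}$ depends only on $S$. So it can be computed on one explicit smoothing.

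These results attach a P-modification to every smoothing of $S$. The ring $R_P$ represents the deformations of $S_P$ together with a morphism to the miniversal family, as in \cite{Art74a}. It is finite over $\defsp(S)$ since Q-modifications are rigid (\ref{finite.lem}). It remains to exclude inseparability (\ref{mono.lem}), and to show that a general deformation of $S_P$ contains no complete curve, even modulo $p$ (\ref{generic.lem}).

\section{Klt singularities and their volumes}

\begin{notation}\label{basic.not}
We represent a singularity $(s,S)$ by a normal, affine surface that is smooth outside $s$. The minimal resolution is $\mu:S^{\rm m}\to S$. Cyclic quotients are quotients by the group scheme $\mu_n$, so $p$ may divide $n$.

We write $\DD=\spec V$, where $V$ is a complete DVR with algebraically closed residue field, uniformizer $t$ and fraction field $K$. A {\it 1-parameter deformation} of $(s,S)$ is a flat, affine morphism $X\to\DD$ of finite type with closed fiber $X_0\cong S$. We shrink $X$ around $s$ whenever convenient. Thus we assume that $X$ is integral and normal, the geometric fibers are normal, and the non-smooth locus is finite over $\DD$. If the generic fiber is smooth, then $X$ is a {\it smoothing.}
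\end{notation}

\begin{say}[Dual graphs]\label{graph.say}
The following hold in every characteristic.
\begin{enumerate}
\item Klt surface singularities are rational. A normal surface singularity is klt iff the exceptional curve of $\mu$ is a normal crossing tree of smooth rational curves, whose graph is that of a complex quotient singularity. Such a graph is either a chain, or a star with 3 arms whose determinants $n_i$ satisfy $\sum 1/n_i>1$. See \cite{Bri} and \cite[Sec.3.3]{Kol13}.
\item If the graph is the chain with continued fraction $n/q$, then $S$ is formally isomorphic to $\Aff^2/\frac1n(1,q)$; see \cite[Sec.2]{LN}.
\item Let $Y$ be proper over a Noetherian local ring, with fibers of dimension $\leq 1$ and $H^1(Y,\OO_Y)=0$. Then every relatively nef line bundle on $Y$ is globally generated and has no $H^1$; see \cite[12.1]{Lip}.
\end{enumerate}
\end{say}

\begin{defn}
Let $F$ be a prime divisor over $S$ with center $s$. We denote its valuation by $v_F$ and its log discrepancy by $A(F)$. Set
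$$
\fa_m(F):=\{f: v_F(f)\geq m\}
\qtq{and}
\vol(F):=\lim_{m\to\infty}\tfrac{2}{m^2}\len\bigl(\OO_S/\fa_m(F)\bigr).
$$
\end{defn}

Over $\CC$ the next formula is well known; see \cite{LiXu}.

\begin{lem}\label{vol.lem}
If $(s,S)$ is klt, then
$$
\min_F A(F)^2\vol(F)=\frac{4}{\ord(s,S)}.
$$
If the dual graph is a star, then the central curve attains the minimum.
\end{lem}

Proof. Take a resolution on which $F$ appears. Let $F^*$ be the exceptional $\QQ$-divisor that contains $F$ with coefficient 1 and is orthogonal to all other exceptional curves. Then $-F^*$ is nef. If $v_F(f)\geq m$, then the exceptional part of $\dv(f)$ is at least $mF^*$, by negative definiteness. Thus $\fa_m(F)=H^0\bigl(\OO(-mF^*)\bigr)$ for divisible $m$. By (\ref{graph.say}.3) and Riemann--Roch, $\vol(F)=-(F^*)^2$.

So $A(F)$ and $\vol(F)$ are determined by the dual graph of the resolution. The blow-ups that produce the resolution from $S^{\rm m}$ can be repeated on any other singularity with the same graph. We may therefore assume that $S=\CC^2/G$.

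For divisible $m$, the ideal $\fa_m(F)\OO_{\CC^2}$ has multiplicity $e=|G|m^2\vol(F)$, and log canonical threshold $c\leq A(F)/m$. By \cite{dFEM}, $c^2e\geq 4$ for every ideal of finite colength at a smooth point of a complex surface. Hence $A(F)^2\vol(F)\geq 4/|G|$. Equality holds for the divisor obtained by blowing up $0\in\CC^2$. In the star case this is the central curve. \qed

\begin{cor}\label{lrq.cor}
Let $G\subset {\rm GL}_{2}$ be a finite, linearly reductive group scheme over $k$, acting freely outside the origin. Then the order of $S=\Aff^2/G$ is the length of $G$.
\end{cor}

Proof. $S$ is F-regular, hence klt, and it determines $G$ \cite[8.1]{LMM}. If the graph is a chain, we are done by (\ref{graph.say}.2).

Otherwise let $C_0$ be the central curve. The scalars act on $S^{\rm m}$. They fix 3 points of $C_0$, hence all of $C_0$. Let $w$ be the weight on its conormal bundle. Then $w\cdot v_{C_0}$ is the valuation given by the grading of $k[u,v]^G$. Since $k[u,v]$ has rank $|G|$ over the invariants, $\vol(C_0)=w^2/|G|$.

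The relative dualizing sheaf of a $G$-torsor is trivial, compatibly with automorphisms that commute with $G$. So, for divisible $N$, a homogeneous generator of $\omega_S^{[N]}$ has the same degree as $(du\wedge dv)^N$. This degree is also $NwA(C_0)$. Thus $A(C_0)=2/w$ and $A(C_0)^2\vol(C_0)=4/|G|$. \qed

\section{Q-modifications}

This section follows \cite[Sec.3]{KSB} and \cite[Sec.4]{Kol23}. The arguments are numerical, so they work over any algebraically closed field.

\begin{defn}\label{QP.defn}
A {\it modification} of $S$ is a proper, birational morphism $\pi:S'\to S$ from a normal surface. It is a {\it Q-modification} if $S'$ is klt and $K_{S'}$ is $\pi$-nef.

The {\it T-singularities} are the Du~Val singularities and the $\Aff^2/\frac1{rn^2}(1,arn-1)$, where $n>1$ and $(a,n)=1$. A modification is a {\it P-modification} if $S'$ has only T-singularities and $K_{S'}$ is $\pi$-ample. Modifications are considered up to isomorphism over $S$.

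Every klt singularity has a P-modification: contract the $(-2)$-curves on $S^{\rm m}$.
\end{defn}

\begin{lem}\label{nef.lem}
Let $\pi:S'\to S$ be a modification of a klt singularity, and write $\pi^*K_S=K_{S'}+\Gamma$. Let $\Theta$ be an effective, exceptional $\QQ$-divisor such that $K_{S'}+\Theta$ is $\pi$-nef, using Mumford's intersection numbers. Then
\begin{enumerate}
\item $\Theta\leq\Gamma$, and so $\rdown{\Theta}=0$,
\item $S'$ is klt and $\pi$ is an isomorphism over the smooth locus, and
\item either $\Gamma=\Theta$, or the support of $\Gamma-\Theta$ is $\pi^{-1}(s)$.
\end{enumerate}
\end{lem}

Proof. The divisor $\Theta-\Gamma$ is exceptional and $\pi$-nef, and the coefficients of $\Gamma$ are $<1$. So the negativity lemma gives (1) and (3). Since $\Gamma\geq 0$, the discrepancies of $S'$ are at least those of $S$, and $\pi$ extracts no divisor with positive discrepancy. This gives (2). \qed

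\begin{lem}\label{nodes.lem}
Let $(s,S)$ be klt. Every exceptional curve of a Q-modification is obtained from $S^{\rm m}$ by repeatedly blowing up nodes of the exceptional curve. Consequently,
\begin{enumerate}
\item if $k'\supset k$ is algebraically closed, then every Q-modification of $S_{k'}$ is defined over $k$, and
\item the set of P-modifications of $S$ is finite, and depends only on the dual graph.
\end{enumerate}
\end{lem}

Proof. Let $F$ be a divisor over $s$. Start with $S^{\rm m}$ and blow up the center of $F$ until it becomes a curve. Assume that at some stage the center is a point on only one exceptional curve $C$. Near this point the pull-back of $K_S$ is $K+cC$ with $c<1$. So $F$ has positive discrepancy. By (\ref{nef.lem}.1) it does not appear on a Q-modification.

A modification is determined by the divisors it extracts. Since $S$ is rational, any set of exceptional curves on a resolution can be contracted \cite{Art62}. This gives (1).

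The degrees of $K_{S'}$ can be read off from the dual graphs. By (\ref{graph.say}.2), so can the property of being a T-singularity. Thus (2) follows from the finiteness over $\CC$ \cite[3.13--14]{KSB}. \qed

\section{Simultaneous Q-modifications}

We extend \cite[3.5]{KSB} to positive and mixed characteristic.

\begin{thm}\label{sim.thm}
Let $X\to\DD$ be a 1-parameter deformation of a klt singularity $(s,S)$. Then there is a projective, birational morphism $\pi:Y\to X$, with $Y$ normal and $\QQ$-factorial, such that
\begin{enumerate}
\item $\pi$ is an isomorphism over $X\setminus\{s\}$ and $\dim\pi^{-1}(s)\leq 1$,
\item $(Y,Y_0)$ is plt and $K_Y$ is $\pi$-nef, and
\item $Y_0\to S$ is a Q-modification and $K_Y|_{Y_0}=K_{Y_0}$.
\end{enumerate}
Furthermore, $\bigoplus_{m\geq 0}\omega_X^{[m]}$ is finitely generated. Its $\proj$, denoted by $X^{\rm c}$, also satisfies {\rm (1--3)}, and $K_{X^{\rm c}}$ is ample over $X$.
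\end{thm}

\begin{say}[Threefolds over a DVR]\label{mmp.say}
We use the following results of Takamatsu and Yoshikawa, which extend those of Hacon and Witaszek \cite{HW}. They hold in every residue characteristic. Let $Z\to X$ be projective and birational, and $(Z,\Delta)$ a $\QQ$-factorial dlt pair.
\begin{enumerate}
\item If $A$ is an ample $\QQ$-divisor, then there are only finitely many $(K_Z+\Delta+A)$-negative extremal rays over $X$, and each is spanned by a curve.
\item Let $R$ be a $(K_Z+\Delta)$-negative extremal ray over $X$. If some component of $\rdown{\Delta}$ is negative on $R$, then the contraction of $R$ exists.
\item If this contraction is small, and another component of $\rdown{\Delta}$ is positive on $R$, then the flip exists.
\item There is no infinite sequence of $(K_Z+\Delta)$-flips whose flipping curves lie in $\rdown{\Delta}$.
\item Let $Y\to\DD$ be flat, quasi-projective, normal and $\QQ$-factorial, with $Y_0$ a normal surface. Let $D$ be an effective $\QQ$-divisor not containing $Y_0$. If $(Y_0,D|_{Y_0})$ is klt, then $(Y,Y_0+D)$ is plt near $Y_0$.
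\end{enumerate}
For (3) see \cite[Thm.1.3]{TY} and the paragraph after it. For the others see \cite[Sec.4]{TY}; special termination (4) is also in \cite[Sec.9]{BMP}. Projective log resolutions exist by \cite{CP,CJS,KW}.
\end{say}

Since $X$ need not be $\QQ$-factorial, we have to arrange that only the steps (\ref{mmp.say}.2--3) occur. We do this by Shokurov's reduction to pl-flips, as in \cite[Sec.4]{HW}.

\begin{lem}\label{mmp.lem}
There is a projective, birational morphism $Y\to X$ such that $(Y,S_Y+E_Y)$ is $\QQ$-factorial and dlt, and $K_Y+S_Y+E_Y$ is nef over $X$. Here $S_Y$ is the birational transform of $S$, and $E_Y$ is the reduced exceptional divisor.
\end{lem}

Proof. Let $Z_1\to X$ be a projective resolution. Choose a reduced curve $D\subset X_\eta$ such that $Z_1\to X$ is an isomorphism over $X_\eta\setminus D$, and $N^1(Z_1/X)$ is spanned by the prime divisors lying over $\bar D\cup S$. By Bertini's theorem on the smooth locus of $X_\eta$, there is a function vanishing on $D$ whose divisor is reduced. Let $H\subset X$ be the closure of this divisor. It is Cartier, since $S$ is.

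Let $Z\to Z_1$ be a log resolution of the preimage of $H+S$, which is an isomorphism elsewhere. Set $\Delta:=S_Z+E_Z$, let $H_Z$ be the birational transform of $H$, and $M$ the pull-back of $H+S$. Then
\begin{itemize}
\item $M$ is effective, numerically trivial over $X$, and has support $\Delta+H_Z$, and
\item the components of $\Delta+H_Z$ span $N^1(Z/X)$.
\end{itemize}
Both properties are preserved by divisorial contractions and flips over $X$. We keep the same notation on the successive models.

First run a $(K_Z+\Delta+H_Z)$-MMP. On any extremal ray, some component of $\Delta+H_Z$ is nonzero. Since $M$ is trivial, there are components of both signs. So the steps exist and terminate by (\ref{mmp.say}.2--4), and $K_Z+\Delta+H_Z$ becomes nef.

Next run a $(K_Z+\Delta)$-MMP with scaling of $H_Z$. Let $\lambda\geq 0$ be minimal such that $K_Z+\Delta+\lambda H_Z$ is nef, and assume that $\lambda>0$. Pick an ample $A$ and an effective $N\sim -A$. The pair $\bigl(Z,\Delta+\frac{\lambda}2H_Z-\epsilon M+\delta N\bigr)$ is klt for $0<\delta\ll\epsilon\ll 1$. By (\ref{mmp.say}.1), applied with $\delta A$, there are only finitely many $\bigl(K_Z+\Delta+\frac\lambda2H_Z\bigr)$-negative extremal rays. One of them, say $R$, satisfies
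$$
(K_Z+\Delta+\lambda H_Z)\cdot R=0\qtq{and} H_Z\cdot R>0.
$$
The pull-back of $H$ is trivial on $R$, so $E\cdot R<0$ for some component $E$ of $E_Z$. Thus $R$ can be contracted.

Assume that the contraction is small, and let $C$ be a contracted curve. It lies in $E$. It also lies in the closed fiber, since a curve in the generic fiber has codimension 1. We claim that some component $F$ of the closed fiber is negative on $R$.

If $E$ is vertical, take $F=E$. Otherwise take any component $F\supset C$, and let $E^\nu\to E$ be the normalization. Since $(Z,E+F)$ is dlt, adjunction gives a plt pair on $E^\nu$ whose reduced boundary is the preimage of $F$. The irreducible components of this curve are therefore disjoint. A component that lies over $C$ is contracted by a birational morphism of $E^\nu$, so it has negative self-intersection. Hence $F\cdot C<0$, as claimed.

The closed fiber is trivial on $R$ and its support lies in $\Delta$. So some component of $\Delta$ is positive on $R$, and the flip exists. The process ends by (\ref{mmp.say}.4). \qed

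\begin{lem}\label{normal.lem}
Let $\pi:Y\to X$ be projective and birational, with $Y$ normal. Assume that (\ref{sim.thm}.1) holds and $(Y,Y_0)$ is plt. Then $R^1\pi_*\OO_Y=0$, the surface $Y_0$ is normal, and $K_Y|_{Y_0}=K_{Y_0}$.
\end{lem}

Proof. $Y_0$ is an irreducible, generically reduced Cartier divisor on a normal scheme, hence integral. It is regular in codimension 1, since the reduced boundary of a 2-dimensional plt pair is regular \cite[2.31]{Kol13}. Then $Y$ is also regular at these points, so there is no different.

Since $S$ is normal, $\pi_*\OO_{Y_0}=\OO_S$. Thus $\pi_*\OO_Y\to\pi_*\OO_{Y_0}$ is surjective, and multiplication by $t$ is injective on $R^1\pi_*\OO_Y$. This sheaf is supported at $s$, so it is 0. The fibers of $\pi$ have dimension $\leq 1$, hence also $R^1\pi_*\OO_{Y_0}=0$.

Let $\nu$ be the normalization of $Y_0$, and set $Q:=\nu_*\OO_{Y_0^\nu}/\OO_{Y_0}$. We get an exact sequence
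$$
0\to\OO_S\to\OO_S\to\pi_*Q\to 0.
$$
Since $Q$ has finite support, $Q=0$. \qed

\begin{say}[Proof of Theorem~\ref{sim.thm}]
Take $\pi:Y\to X$ as in (\ref{mmp.lem}). Where $X\to\DD$ is smooth, $X$ is regular and $(X,S)$ is plt. Over this locus $\pi$ is small by the negativity lemma, hence an isomorphism.

Let $S'$ be the normalization of $S_Y$, and write
$$
(K_Y+S_Y+E_Y)|_{S'}=K_{S'}+\Theta.
$$
Then $\Theta$ is effective and exceptional over $S$, so $\rdown\Theta=0$ by (\ref{nef.lem}). If $E_Y$ met $S_Y$, then the intersection would contain a curve, giving a component of $\Theta$ with coefficient 1. Thus $E_Y\cap S_Y=\emptyset$.

The fiber $\pi^{-1}(s)$ is connected, lies in $S_Y\cup E_Y$, and meets $S_Y$. So, after shrinking $X$, we have $E_Y=0$. This gives (1) and (2). Now (3) follows from (\ref{normal.lem}) and (\ref{nef.lem}.2).

By (\ref{normal.lem}) and (\ref{graph.say}.3), $K_Y$ is $\pi$-semiample. Thus $X^{\rm c}$ exists and $Y\to X^{\rm c}$ is crepant. So $(X^{\rm c},X^{\rm c}_0)$ is plt, and (\ref{normal.lem}) applies to $X^{\rm c}$ as well. \qed
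\end{say}

\section{Semicontinuity of the order}

We compare volumes first along a Q-modification, and then in a family whose total space is $\QQ$-factorial. In characteristic 0, these two steps are special cases of results of \cite{LiuXu} and \cite{BL}. The use of flat limits of ideals is taken from \cite{BL}.

\begin{lem}\label{mod.vol.lem}
Let $\pi:S'\to S$ be a Q-modification of a klt singularity, and $y\in\pi^{-1}(s)$ a closed point. Then $\ord(y,S')\leq\ord(s,S)$. The inequality is strict unless $K_{S'}=\pi^*K_S$.
\end{lem}

Proof. Let $F$ be a divisor over $y$ that attains the minimum in (\ref{vol.lem}). By (\ref{nef.lem}), its log discrepancy over $S$ is at most its log discrepancy over $S'$, and strictly less if $\Gamma\neq 0$. The map $\OO_S/\fa_m(F)\to\OO_{S',y}/\fa_m(F)$ is injective, so its volume over $S$ is at most its volume over $S'$. Now apply (\ref{vol.lem}) to $S$. \qed

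\begin{lem}\label{ideal.lem}
Let $(y,S')$ be a klt surface singularity, $\fb$ an $\fm_y$-primary ideal, and $c>0$ rational. Assume that $A(F)>c\,v_F(\fb)$ for every divisor $F$ over $y$. Then there are $f_1,\dots,f_l\in\fb$ such that $\bigl(S',\frac cl\sum_j\dv(f_j)\bigr)$ is klt at $y$.
\end{lem}

Proof. Take a log resolution on which $\fb$ generates $\OO(-Z)$. Let $C=\sum C_i$ be the exceptional curve, and $K+\Gamma$ the pull-back of $K_{S'}$. By assumption $\Gamma+cZ\leq(1-\epsilon)C$ for some $0<\epsilon<1$.

Choose the $f_j$ one at a time, so that the curves $D_j:=\dv(f_j)-Z$ meet $C$ in pairwise disjoint, finite sets. The multiplicity of $\sum D_j$ at a point of $C_i$ is then at most $-Z\cdot C_i$. For $l\gg 1$, the divisor $\frac{c}{\epsilon l}\sum D_j$ has multiplicity $<1$ along $C$, so it is klt there. Since $C$ is log canonical, $(1-\epsilon)C+\frac cl\sum D_j$ is klt by convexity. \qed

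\begin{say}[Proof of Theorem~\ref{order.thm}]
A finite base change of $\DD$ does not change $S$, or whether $K_X$ is $\QQ$-Cartier. So we may assume that $x$, a given resolution of $(x,X_{\bar\eta})$, and its exceptional curves are all defined over $K$. Let $\pi:Y\to X$ be as in (\ref{sim.thm}). Since $(Y,Y_0)$ is plt and $Y_\eta=X_\eta$, these curves have discrepancies $>-1$. Thus $(x,X_{\bar\eta})$ is klt.

Repeat this with a resolution that contains a divisor $F$ over $x$ such that
$$
A(F)^2\vol(F)=4/\ord(x,X_{\bar\eta}).
$$
The closure of $x$ in $Y$ is a section of $Y\to\DD$. It meets $Y_0$ at a point $y\in\pi^{-1}(s)$. Set
$$
I_m:=\OO_Y\cap\fa_m(F)\qtq{and}\fb_m:=I_m\OO_{Y_0}.
$$
Then $\OO_Y/I_m$ is finite and free over $V$. Hence $\fb_m$ is $\fm_y$-primary and has the same colength as $\fa_m(F)$. Also $\fb_m\fb_{m'}\subset\fb_{m+m'}$. For such a graded family in an analytically unramified local ring, the asymptotic multiplicity equals the asymptotic colength \cite[6.5]{Cut}. That is,
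$$
\lim_{m\to\infty} e(\fb_m)/m^2=\vol(F).
$$

Fix $m$ and set $c:=A(F)/m$. We claim that there is a divisor $F'$ over $(y,Y_0)$ such that $A(F')\leq c\,v_{F'}(\fb_m)$. If not, take $f_1,\dots,f_l\in\fb_m$ as in (\ref{ideal.lem}), lift them to $\tilde f_j\in I_m$, and set $D:=\frac cl\sum\dv(\tilde f_j)$. By (\ref{mmp.say}.5), $(Y,Y_0+D)$ is plt near $y$, hence at $x$. This is impossible, since $v_F(D)\geq cm=A(F)$.

Set $u:=v_{F'}(\fb_m)$. Then $\fb_m^j\subset\fa_{ju}(F')$ for every $j$. Using (\ref{vol.lem}) we get
$$
e(\fb_m)\geq u^2\vol(F')\geq\frac{m^2}{A(F)^2}\,A(F')^2\vol(F')\geq\frac{m^2}{A(F)^2}\cdot\frac4{\ord(y,Y_0)}.
$$
Letting $m\to\infty$ and applying (\ref{mod.vol.lem}) gives
$$
\ord(x,X_{\bar\eta})\leq\ord(y,Y_0)\leq\ord(s,S).
$$
If equality holds, then $K_Y$ is numerically $\pi$-trivial. So $X^{\rm c}=X$, and $K_X$ is $\QQ$-Cartier. \qed
\end{say}

\begin{say}[Proof of Corollary~\ref{lmm.cor}]
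Dimensions $\geq 3$ are settled in \cite[Sec.12]{LMM}. For surfaces, we may extend the DVR so that it is complete with algebraically closed residue field. A deformation of the formal germ is the completion of a pull-back of the algebraic miniversal family (\ref{versal.say}). Completion does not change the singularities of the generic fiber. Now use Theorem~\ref{order.thm} and (\ref{lrq.cor}). \qed
\end{say}

\section{KSB smoothings}

\begin{defn}
Let $Y\to\spec A$ be a flat family of normal surfaces, and $j:U\to Y$ the inclusion of the smooth locus. Set $\omega^{[m]}_{Y/A}:=j_*\omega_{U/A}^m$. We call $Y$ a {\it KSB deformation} if these sheaves are flat over $A$ and commute with base change, for every $m\in\ZZ$.

For Artinian $A$, this holds iff each $\omega^m_{U/A}$ extends to a coherent sheaf that is flat over $A$ and whose closed fiber is $S_2$. The condition can be checked on the completions at the singular points. It is automatic at the Du~Val points.

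From now on, {\it Artin ring} means a local, Artinian $W$-algebra with residue field $k$.
\end{defn}

\begin{say}[Deformations of T-singularities]\label{T.say}
The usual description \cite{KSB,LN} works for every $p$ if we think of a $\mu_n$-action as a grading. Give $x,y,z$ the degrees $1,-1,a\in\ZZ/n$. The completed local ring of $\Aff^2/\frac1{rn^2}(1,arn-1)$ is the degree 0 part of
$$
B:=k[[x,y,z]]/(xy-z^{rn}).
$$

Let $A$ be an Artin ring, $f\in A[[x,y,z]]$ a lifting of $xy-z^{rn}$ of degree 0, and $B_A:=A[[x,y,z]]/(f)$. The graded pieces of $B_A$ are flat over $A$, with Cohen--Macaulay closed fibers. Outside the origin, $\spec B_A$ is a $\mu_n$-torsor over its quotient. Its dualizing sheaf is therefore pulled back from the quotient. It is generated by $dx\wedge dy\wedge dz/df$, which has degree $a$. So $\omega^{[m]}$ of the quotient is the piece of degree $-ma$, and the quotient is a KSB deformation. In particular $B\cong\bigoplus_{m=0}^{n-1}\omega^{[m]}$, where the product is defined by a generator $\sigma$ of $\omega^{[n]}$.

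Conversely, take a KSB deformation over $A$ and lift $\sigma$. Then $\bigoplus_{m=0}^{n-1}\omega^{[m]}$ is a flat, graded deformation of $B$. Lifting $x,y,z$ to homogeneous elements shows that it is one of the $B_A$.

The degree 0 part of the Tjurina algebra of $xy-z^{rn}$ has basis $1,z^n,\dots,z^{(r-1)n}$, whether or not $p$ divides $rn$. Thus KSB deformations are unobstructed, and
$$
\bigl(xy=z^{rn}+\tsum_{i=0}^{r-1}c_iz^{in}\bigr)/\tfrac1n(1,-1,a)
\eqno{(\ref{T.say}.1)}
$$
is a versal KSB deformation over $W[[c_0,\dots,c_{r-1}]]$.

\medskip
{\it Claim \ref{T.say}.2.} Every T-singularity has a KSB smoothing over $k[[t]]$.
\medskip

For a Du~Val singularity $(f=0)$, take $f+t\ell$, where $\ell$ is a general polynomial of degree $\leq 1$.

In the other cases, take the quotient of $xy=g(z^n)$, where $g(w)=\prod_{i=1}^r(w-\lambda_it)$ and the $\lambda_i\in k^*$ are distinct. Choose $e$ such that $ae\equiv 1\bmod n$. Where $z\neq 0$, the quotient has coordinates $x'=xz^{-e}$, $y'=yz^e$, $w=z^n$, and equation $x'y'=g(w)$. Its generic fiber is smooth. Along $z=0$, the generic fiber of the cover is smooth and the action is free, so the quotient is again smooth. \qed
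\end{say}

The next numerical fact is known over $\CC$; compare \cite{LW}. We include the short computation.

\begin{lem}\label{integral.lem}
Let $(s,S)$ be a klt singular point, and write $\mu^*K_S=K_{S^{\rm m}}+\Delta$. If $\Delta^2\in\ZZ$, then $S$ is a T-singularity.
\end{lem}

Proof. Write $\Delta=\sum d_iC_i$ and $C=\sum C_i$. Let $\nu_i$ be the valence of $C_i$ in the dual graph. We may assume that $S$ is not Du~Val, so $0<d_i<1$ for every $i$. By assumption,
$$
\delta:=\Delta^2+K_{S^{\rm m}}\cdot C=-(K_{S^{\rm m}}+C)\cdot\Delta=\tsum_i(2-\nu_i)d_i
$$
is an integer.

For a star with center $C_0$ and ends $C_1,C_2,C_3$, we have $\delta=d_1+d_2+d_3-d_0$. Solving the linear equations along the $i$th arm gives $d_i=1-(q_i+1-d_0)/n_i$, where $1\leq q_i\leq n_i-1$. Set $\theta:=\sum 1/n_i>1$. Then
$$
0<d_0(\theta-1)\leq\delta\leq 3-(2-d_0)\theta-d_0<1,
$$
a contradiction.

For the chain $N/q$ we have $0<\delta=2-(q+q'+2)/N<2$, where $qq'\equiv 1\bmod N$ and $0<q'<N$. Thus $q+q'+2=N$, and $N$ divides $(q+1)^2$. Write $N=gn$ and $q+1=ga$ with $(a,n)=1$. Then $n$ divides $g$, so $N=rn^2$ and $q=arn-1$. \qed

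\begin{say}[Proof of Theorem~\ref{T.thm}]
$X$ is regular outside $s$. By \cite{CP}, there is a proper, flat compactification $\bar X\to\DD$ that is regular outside $s$. Its closed fiber $\bar S$ may be nonreduced, but it is Gorenstein outside $s$. Let $\tilde S\to\bar S$ be obtained by taking the minimal resolution at $s$.

If $Z$ is a proper, Gorenstein scheme of pure dimension 2 over a field, then $\chi(\omega_Z^m)$ is a polynomial in $m$ of degree $\leq 2$. By duality it has the same value at 0 and 1. So
$$
\chi(\omega_Z^m)=\chi(\OO_Z)+\tbinom m2\kappa(Z)\qtq{for some}\kappa(Z)\in\ZZ.
$$
This applies to $\tilde S$ and to $\bar X_\eta$. They have the same $\chi(\OO)$, since $S$ is rational.

The map $\omega_{\bar X}^{[m]}|_{\bar S}\to\omega_{\bar S}^{[m]}$ is injective, and its cokernel is supported at $s$. Let $\ell(m)$ be the length of the cokernel. The difference
$$
\gamma(m):=\chi\bigl(\omega_{\bar S}^{[m]}\bigr)-\chi\bigl(\omega_{\tilde S}^m\bigr)
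=\len\bigl(\omega_S^{[m]}/\mu_*\omega^m_{S^{\rm m}}\bigr)+\len R^1\mu_*\omega^m_{S^{\rm m}}
$$
depends only on the formal germ $(s,S)$. Since $\omega_{\bar X}^{[m]}$ is flat over $\DD$,
$$
\ell(m)=\gamma(m)+\tbinom m2\bigl(\kappa(\tilde S)-\kappa(\bar X_\eta)\bigr).
$$

Assume that $m>1$ and $mK_X$ is Cartier. Then $\ell(m)=0$. The pull-back of $\omega_{\bar S}^{[m]}$ is $\omega^m_{\tilde S}(m\Delta)$, and it is trivial near the exceptional curve. So $\gamma(m)=\chi(\OO_{m\Delta})=-\binom m2\Delta^2$. Therefore
$$
\Delta^2=\kappa(\tilde S)-\kappa(\bar X_\eta)\in\ZZ.
$$
By (\ref{integral.lem}), $S$ is smooth or a T-singularity. Moreover, for every $m$,
$$
\ell(m)=\gamma(m)+\tbinom m2\Delta^2
$$
does not depend on the smoothing. It is 0 for the smoothing (\ref{T.say}.2), hence also for $X$.

Thus the restrictions of $X$ to the $V/(t^i)$ are KSB deformations. The equation follows from the versality of (\ref{T.say}.1). \qed
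\end{say}

\section{Deformations of P-modifications}

In characteristic $p$, vector fields on $S$ need not lift to a modification. For this reason we deform the morphism $S_P\to S$, and not just $S_P$. We assume from now on that $s$ is a singular point.

\begin{say}[The miniversal family]\label{versal.say}
By \cite{Elk}, the miniversal deformation of $S$ is algebraic. That is, there is a $W$-scheme $\bB$ of finite type, a point $b\in\bB(k)$, and a flat, affine family of finite type over $\bB$, which has fiber $S$ at $b$ and is miniversal there. Passing to an \'etale neighborhood of $b$ and shrinking the family, we may assume that the geometric fibers are normal surfaces, and the non-smooth locus $\Sigma$ is finite over $\bB$. By openness of versality \cite[4.4--5]{Art74b}, we may also assume that the family is formally versal at every geometric point of $\bB$.

Set $R:=\hat\OO_{\bB,b}$, so that $\defsp(S)=\spec R$. For an $R$-algebra $A$, let $X_A$ be the induced family. We use $\Sigma$ for its non-smooth locus too.
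\end{say}

\begin{defn}
Let $\pi:S_P\to S$ be a P-modification. For an Artin ring $A$, let $F_P(A)$ be the set of isomorphism classes of the following data:
\begin{enumerate}
\item a local $W$-homomorphism $R\to A$,
\item a KSB deformation $Y_A$ of $S_P$, and
\item an $A$-morphism $Y_A\to X_A$ that extends $\pi$.
\end{enumerate}
\end{defn}

\begin{prop}\label{rep.prop}
With the above notation, the following hold.
\begin{enumerate}
\item Let $A'\to A$ be surjective, and fix an element of $F_P(A)$. Every KSB deformation $Y_{A'}$ that lifts $Y_A$ is part of a lifting of this element.
\item $F_P$ is pro-represented by $R_P\cong W[[t_1,\dots,t_d]]$ for some $d$.
\item Any KSB deformations over $k[[t]]$ of the singular points of $S_P$ are induced by a homomorphism $R_P\to k[[t]]$.
\end{enumerate}
\end{prop}

Proof. Since $H^1(S_P,\OO_{S_P})=0$, the ring $H^0(Y_{A'},\OO)$ is flat over $A'$ and commutes with base change \cite{Wah76}. So its spectrum is a lifting of $X_A$. By versality, it is isomorphic to $X_{A'}$ for some lifting $R\to A'$, by an isomorphism that extends the given one. This proves (1).

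The data have no automorphisms, since $Y_A\to X_A$ is an isomorphism on a scheme-theoretically dense open set. Flat schemes and flat sheaves glue over fiber products $A'\times_AA''$, when one of the maps is surjective. So $F_P$ commutes with these fiber products. The kernel of the map from $F_P(k[\epsilon])$ to the first order deformations of $S_P$ is $H^0(S,T_S)/H^0(S_P,T_{S_P})$. Both this kernel and the target are finite dimensional. Thus $F_P$ is pro-representable by \cite{Sch}.

Cover $S_P$ by affine open sets whose pairwise intersections are smooth. Given a deformation and a small extension, any liftings at the singular points extend to these open sets. The obstruction to gluing lies in $H^2(S_P,T_{S_P})$; see \cite[Sec.4]{LN}. This group is 0, since $S$ is affine and the fibers of $\pi$ have dimension $\leq 1$. Together with (1), this proves (3). Using also (\ref{T.say}), it shows that $F_P$ is unobstructed, which proves (2). \qed

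\begin{prop}\label{alg.prop}
The universal formal family is induced by a projective morphism $\pi:\bY\to X_{R_P}$ with the following properties.
\begin{enumerate}
\item $\bY$ is flat over $R_P$, and its geometric fibers are normal surfaces with $H^1(\OO)=0$.
\item For some $N>0$ there is an ample line bundle $L$ that agrees with $\omega^N_{\bY/R_P}$ outside a closed subset that is finite over $R_P$.
\item The fibers of $\pi$ have dimension $\leq 1$, and $\pi$ is an isomorphism outside $\Sigma$.
\end{enumerate}
\end{prop}

Proof. Let $\hat X$ be the spectrum of the $\fm_{R_P}$-adic completion of $\OO(X_{R_P})$. Choose $N$ such that $NK_{S_P}$ is Cartier. On the formal family, $\omega^{[N]}$ is an ample line bundle. By Grothendieck's existence theorem, we get a projective morphism $\hat Y\to\hat X$, an ample line bundle $L$, and a map $\omega^{\otimes N}\to L$, where $\omega$ is the relative dualizing sheaf. The scheme $\hat Y$ is flat over $R_P$.

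A closed subset of $\hat X$ or of $\hat Y$ whose closed fiber is finite, is finite over $R_P$. So $\omega^{\otimes N}\to L$ is an isomorphism outside such a set. Similarly, there is a closed subscheme $Z\subset\hat X$, finite over $R_P$ and containing $\Sigma$, such that $\hat Y\cong\hat X$ and $L\cong\omega^N$ over the complement of $Z$.

Now $Z$ is also a closed subscheme of $X_{R_P}$, and $\hat X\to X_{R_P}$ is flat and an isomorphism over $Z$. By \cite[Tag 05E5]{Stacks}, we can glue the algebra $\bigoplus_m H^0(\hat Y,L^m)$ on $\hat X$ to the algebra $\bigoplus_m\omega^{mN}$ on $X_{R_P}\setminus Z$. Let $\bY$ be the $\proj$ of the result. It is flat over $R_P$ and satisfies (2).

Every point of $\pi^{-1}(Z)$ specializes to a point of $S_P$. By openness, the geometric fibers of $\bY$ are normal surfaces, and the fibers of $\pi$ have dimension $\leq 1$. Then $H^1(\bY,\OO_\bY)$ is a finite $R_P$-module that commutes with base change, so it is 0.

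Each geometric fiber of $\bY$ is thus a modification with ample canonical class. By (\ref{nef.lem}.2), it is an isomorphism over the smooth points. Since $\bY$ is flat, $\pi$ is an isomorphism outside $\Sigma$. \qed

\medskip

The proof of the next lemma is the rigidity argument of \cite[Secs.5 and 10]{Kol23}.

\begin{lem}\label{finite.lem}
$R_P$ is finite over $R$.
\end{lem}

Proof. Both rings are complete, so it is enough to show that $R_P/\fm_RR_P$ has dimension 0. If not, there is a local homomorphism $\psi:R_P/\fm_RR_P\to V=k[[t]]$ that does not factor through $k$. It gives a modification $Y_V\to S\times\DD$.

By (\ref{nef.lem}.2) and (\ref{nodes.lem}.1), the geometric generic fiber of $Y_V$ comes from a Q-modification $S'\to S$, and $K_{S'}$ is ample. After a finite base change, $Y_V$ and $S'\times\DD$ have the same generic fiber. Their closed fibers are irreducible and birational to $S$. So they are isomorphic in codimension 1. Both are normal with ample canonical class, hence they are isomorphic over $S\times\DD$.

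Thus $\psi$ classifies the constant family. Since $R_P$ pro-represents $F_P$, it follows that $\psi$ factors through $k$, a contradiction. \qed

\begin{lem}\label{generic.lem}
Set $R':=R_P/pR_P$, and let $K$ be its fraction field. Then $X_K$ is smooth.
\end{lem}

Proof. Let $\bY'$ be the restriction of $\bY$ to $R'$. Its non-smooth locus is proper over $R'$. By (\ref{T.say}.2) and (\ref{rep.prop}.3) it does not dominate $\spec R'$, so $Y_K$ is smooth. Since $X_K$ is normal, it remains to show that $Y_K\to X_K$ contracts no curve.

Assume that $C\subset Y_{\bar K}$ is an irreducible, contracted curve. By (\ref{alg.prop}.1--2), $C\cong\PP^1$ and $C^2\leq -3$. Its normal bundle $N_C$ has $H^0(N_C)=0$ and $H^1(N_C)\neq 0$. So $C$ is an unramified point of the Hilbert scheme, and it is defined over a finite, {\it separable} extension $K'/K$.

Coherent sheaves on $Y_{K'}$ have no $H^2$. Hence the map
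$$
H^1\bigl(\bY',T_{\bY'/R'}\bigr)\otimes_{R'}K'=H^1\bigl(Y_{K'},T_{Y_{K'}}\bigr)\to H^1(C,N_C)
$$
is surjective. Pick $\theta\in H^1\bigl(\bY',T_{\bY'/R'}\bigr)$ with nonzero image. It defines a locally trivial deformation $\bY_\theta$ of $\bY'$ over $R'[\epsilon]$, and $C$ does not lift to $\bY_\theta\otimes K'[\epsilon]$.

Set $R'_i:=R'/\fm_{R'}^i$. The restrictions of $\bY_\theta$ to the $R'_i[\epsilon]$ are KSB deformations. Apply (\ref{rep.prop}.1) successively to the surjections
$$
R'_{i+1}[\epsilon]\to R'_i[\epsilon]\times_{R'_i}R'_{i+1}.
$$
We get a derivation $\partial$ of $R'$ such that $\bY_\theta$ is formally isomorphic to the pull-back $\bY_\partial$ of $\bY'$ by $1+\epsilon\partial:R'\to R'[\epsilon]$. The isomorphism is the identity modulo $\epsilon$.

Since $K'/K$ is separable, $\partial$ extends to $K'$. Pulling back $C$ by $1+\epsilon\partial$ gives a lifting $C_\epsilon\subset\bY_\partial\otimes K'[\epsilon]$. The scheme-theoretic image $Z$ of $C_\epsilon$ in $\bY_\partial$ is supported over $\Sigma$, so it is proper over $R'[\epsilon]$. Therefore the formal morphism from $Z$ to $\bY_\theta$ is algebraic \cite[III.5.4.1]{EGA}. The composite $C_\epsilon\to Z\to\bY_\theta$ gives a lifting of $C$, a contradiction. \qed

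\section{The normalization of the deformation space}

Let $\defsp^\circ(S)\subset\defsp(S)$ be the open set over which the fibers are smooth. By (\ref{nodes.lem}.2) and (\ref{finite.lem}), we have a finite morphism
$$
\tau:\textstyle\coprod_P\spec R_P\to\defsp(S).
$$

\begin{lem}\label{dense.lem}
$\defsp^\circ(S)$ is regular and dense in $\defsp(S)$. Similarly, $\defsp^\circ(S)_k$ is regular and dense in $\defsp(S)_k$.
\end{lem}

Proof. Smooth, affine schemes are unobstructed. By versality, $\bB$ is smooth over $W$ wherever the fiber is smooth. Since $\spec R\to\bB$ is a regular morphism, this gives the regularity claims.

Let $\xi$ be a generic point of $\bB$, or of $\bB_k$, that specializes to $b$. We need to show that the fiber over $\xi$ is smooth. Let $\kappa$ be an algebraic closure of $k(\xi)$. By Theorem~\ref{order.thm}, applied to a DVR that realizes the specialization, the fiber over $\kappa$ is klt. Each of its singular points has a P-modification, hence a smoothing over $\kappa[[t]]$ by (\ref{generic.lem}). These come from a formal deformation of the affine fiber. By versality, that deformation is induced by a morphism from $\spec\kappa[[t]]$ to $\bB$, respectively to $\bB_k$.

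The closed point maps to $\xi$, hence so does the generic point. The pull-back of $\Sigma$ is finite over $\kappa[[t]]$, and it is killed by a power of $t$. Thus $\Sigma$ has no point over $\xi$. \qed

\begin{lem}\label{onto.lem}
The image of $\tau$ contains $\defsp^\circ(S)$.
\end{lem}

Proof. The image is closed, and the primes $\fp$ with $\dim R/\fp=1$ are dense in $\defsp^\circ(S)$. Let $V$ be the normalization of such an $R/\fp$. It is a complete DVR with residue field $k$, and $X_V$ is a smoothing of $S$.

Let $X_V^{\rm c}\to X_V$ be as in (\ref{sim.thm}). Apply Theorem~\ref{T.thm} at the singular points of the closed fiber of $X_V^{\rm c}$. We get that this fiber is a P-modification $S_P$, and the restrictions of $X^{\rm c}_V$ to the $V/(t^i)$ are KSB deformations. Thus $R\to V$ factors through $R_P$. \qed

\begin{lem}\label{mono.lem}
Over $\defsp^\circ(S)$, the morphism $\tau$ is a closed embedding.
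\end{lem}

Proof. Since $\tau$ is finite, it is enough to show that it is a monomorphism over $\defsp^\circ(S)$.

Take two P-modifications $S_P$ and $S_{P'}$, possibly equal. Let $A$ be the quotient of $R_P\otimes_RR_{P'}$ by the ideal of those elements that vanish over $\defsp^\circ(S)$. We may assume that $A\neq 0$. Then $A$ is a complete, local ring with residue field $k$, and all its associated primes lie over $\defsp^\circ(S)$. We need to show that $P=P'$, and the two maps $R_P\to A$ agree.

Pulling back (\ref{alg.prop}) gives $Y_A\to X_A$ and $Y'_A\to X_A$. Both are isomorphisms over the smooth locus $U\subset X_A$. Let $y\in Y_A\setminus U$, and let $\fp\in\spec A$ be its image. The fiber of $X_A$ over $\fp$ is singular, so $\fp$ is not an associated prime. Also, $y$ is not a generic point of its fiber, and this fiber is normal. By flatness, $Y_A$ has depth $\geq 2$ at $y$. Therefore, for divisible $N$,
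$$
Y_A=\proj\textstyle\bigoplus_m H^0(Y_A,L^m)=\proj\bigoplus_m H^0\bigl(U,\omega_{U/A}^{mN}\bigr).
$$
The same holds for $Y'_A$, so $Y_A\cong Y'_A$ over $X_A$. The closed fibers show that $P=P'$. The two maps agree by the universal property of $R_P$. \qed

\begin{say}[Proof of Theorem~\ref{comp.thm}]
By (\ref{onto.lem}--\ref{mono.lem}), $\tau$ is a surjective, closed embedding over $\defsp^\circ(S)$. The latter is reduced by (\ref{dense.lem}), so $\tau$ is an isomorphism there.

The open set $\defsp^\circ(S)$ is dense in $\defsp(S)$ by (\ref{dense.lem}). Its preimage is dense in every $\spec R_P$ by (\ref{generic.lem}). Since $\tau$ is finite and the $R_P$ are regular, $\tau$ is the normalization of $\red\defsp(S)$. The same two lemmas give density and regularity modulo $p$, so the argument also applies to $\tau\times_Wk$.

Generic reducedness is part of (\ref{dense.lem}). Finally, the bijection with (\ref{comp.thm}.4) follows from (\ref{nodes.lem}.2) and the case $k=\CC$. \qed
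\end{say}

\end{document}
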